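\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,times}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\MoM}{\textup{MoM}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The third moment of moments of the Riemann zeta function and the sixth moment of Dirichlet $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain an unconditional asymptotic formula for the third moment of moments
\[
\frac1T\int_T^{2T}\bigg(\int_{|h|\le H}|\zeta(\tfrac12+it+ih)|^2\,dh\bigg)^3dt
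\]
as soon as $H\ge T^{1/9+\ve}$. We also prove the corresponding upper bound for Dirichlet $L$-functions modulo a power $q$ of a fixed odd prime. In particular, their sixth moment is $O(q^{11/9+\ve})$, which improves on the exponent $5/4$. The main idea is to use the short second moment itself as a non-negative weight inside the Hal\'asz--Montgomery method.
\end{abstract}

\maketitle

\section{Introduction}

The moments of moments of the Riemann zeta function,
\[
\MoM_{T,H}(k,\beta):=\frac1T\int_T^{2T}\bigg(\int_{|h|\le H}|\zeta(\tfrac12+it+ih)|^{2\beta}\,dh\bigg)^kdt,
\]
measure how unevenly the mass of $|\zeta|^{2\beta}$ is shared among intervals of length $H$. Fyodorov and Keating \cite{FK} predicted their size for bounded $H$, and Bailey and Keating \cite{BK} derived the prediction for integer $k$ and $\beta$ from the conjectures on shifted moments. For $H=(\log T)^\theta$, Curran \cite{Curran} found the order of $\MoM_{T,H}(2,\beta)$ unconditionally when $\beta\le1$. Upper bounds for larger exponents are available on the Riemann hypothesis \cite{Curran2}.

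The unconditional upper bounds rest on the fourth moment of zeta, so they stop at $k\beta=2$. The first integral case beyond this point is $\MoM_{T,H}(3,1)$, which is a sixth moment averaged over shifts. Here even the bound
\begin{equation}\label{eqn:goal}
\MoM_{T,H}(3,1)\ll T^\ve H^3
\end{equation}
is difficult. For $H=1$ it is equivalent to $\int_0^T|\zeta(\frac12+it)|^6dt\ll T^{1+\ve}$, and one would like to prove it for $H$ as small as possible. Ivi\'c \cite{Ivic05} obtained \eqref{eqn:goal} for $H\ge T^{1/7+\ve}$, and the large value estimate behind Heath-Brown's twelfth moment \cite{HB} allows $H\ge T^{1/8}$. The exponent $1/8$ comes from the point where the mean value theorem and the Hal\'asz--Montgomery inequality give the same bound. This point also accounts for the classical bound $T^{5/4+\ve}$ for the sixth moment, which de Faveri and Pandey \cite{dFP} recently improved to $T^{5/4-1/60+\ve}$. Their estimate beats the fourth moment for values of $|\zeta|$ above $T^{7/60}$.

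Our first result reaches the exponent $1/9$.

\begin{theorem}\label{thm:zeta}
Let $\ve>0$. If $1\le H\le T^{1/3}$ then
\[
\MoM_{T,H}(3,1)\ll_\ve T^\ve\big(H^3+T^{2/9}H\big).
\]
If moreover $H\ge T^{1/9}$ then
\[
\MoM_{T,H}(3,1)=\frac{8H^3}{T}\int_T^{2T}\Big(\log\frac t{2\pi}+2\gamma\Big)^3dt+O_\ve\Big(T^\ve\big(H^{5/2}+T^{1/6}H^{3/2}\big)\Big).
\]
\end{theorem}

For $H>T^{1/3}$ the inner integral has a classical asymptotic formula at every $t$. Taking $H=1$ gives the exponent $11/9=5/4-1/36$ for the sixth moment of zeta. In the other direction, H\"older's inequality passes the whole of any loss in the sixth moment on to $\MoM_{T,H}(3,1)$, so it yields no range for \eqref{eqn:goal}. Indeed, an interval can carry a large mass without containing any very large value.

The method also applies to Dirichlet $L$-functions of prime power modulus $q$, where cosets of characters play the role of short intervals. Mili\'cevi\'c and White \cite{MW} bounded the twelfth moment of this family by $q^{2+\ve}$, and interpolation with the fourth moment gives $q^{5/4+\ve}$ for the sixth.

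\begin{theorem}\label{thm:depth}
Let $q$ be a power of an odd prime $p$, and let $H$ be a proper divisor of $q$. Then
\[
\sideset{}{^*}\sum_{\chi\bmod q}\bigg(\sum_{\psi\bmod H}|L(\tfrac12,\chi\psi)|^2\bigg)^3\ll_{p,\ve}q^{1+\ve}\big(H^3+q^{2/9}H\big),
\]
where the star restricts to primitive characters. In particular
\[
\sideset{}{^*}\sum_{\chi\bmod q}|L(\tfrac12,\chi)|^6\ll_{p,\ve}q^{11/9+\ve}.
\]
\end{theorem}

\begin{rmk}
These theorems do not give the expected bound for the windows $H=(\log T)^\theta$ of \cite{Curran}. That would require the sixth moment conjecture up to a factor $T^\ve$.
\end{rmk}

We deduce Theorem \ref{thm:zeta} from a count of the intervals of large mass.

\begin{theorem}\label{thm:large}
Let $\ve>0$, $T^{1/9}\le H\le T^{1/3}$ and $G\ge HT^\ve$. Any collection of disjoint intervals $I\subset[T/2,3T]$ of length $H$ with $\int_I|\zeta(\frac12+it)|^2dt\ge G$ has
\[
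\ll_\ve T^{7/6+\ve}H^{1/2}G^{-3}
\]
members.
\end{theorem}

The proof starts as in \cite{HB}. A large mass forces an exponential sum with nearly square-root phases to be large on some set $W$. The Hal\'asz--Montgomery method and Poisson summation then produce oscillatory kernels $K_m$, whose norms on $\ell^2(W)$ we must bound. We take from de Faveri and Pandey the plan of treating each $m$ separately and of exploiting the nearly quadratic phase of $K_m$. They show that a function $h=K_mc$ cannot concentrate on $W$ by estimating its $L^4$ norm through the additive energy of $W$.

We instead integrate $|h|^2$ against the short second moment of zeta. This weight is non-negative, it is large on $W$, and it has an explicit expansion whose coefficients are bounded by the divisor function. The frequencies in that expansion and the frequencies in $|h|^2$ are both almost proportional to $t^{-1/2}$. Consequently each off-diagonal term of $|h|^2$ interacts with only a few terms of the expansion. No information on the additive structure of $W$ is needed. Replacing a sparse set by a majorant with small Fourier coefficients is familiar from the restriction estimates of Bourgain \cite{Bourgain} and Green \cite{Green}. A related positivity argument underlies the energy bounds of Guth and Maynard \cite{GM}.

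Section \ref{sec:short} records the formulae for short second moments. We prove Theorems \ref{thm:zeta} and \ref{thm:large} in section \ref{sec:upper} and Theorem \ref{thm:depth} in section \ref{sec:depth}. We write $A\lesssim B$ if $A\ll_\ve T^\ve B$ for every $\ve>0$, and call a quantity negligible if it is $O_j(T^{-j})$ for every $j$. For Dirichlet $L$-functions $q$ replaces $T$, and constants may depend on $p$. We put $e(x)=e^{2\pi ix}$ and $\widehat\phi(\eta)=\int_\R\phi(u)e^{i\eta u}du$. Given a kernel $K$ and a finite set $W$, the operator norm of the matrix $(K(t,t'))_{t,t'\in W}$ is denoted $\|K\|_W$.

\section{Short second moments}\label{sec:short}

\subsection{The zeta function}
Define
\[
f(t,x)=2t\arsinh\sqrt{\frac{\pi x}{2t}}+\sqrt{2\pi xt+\pi^2x^2}-\frac\pi4,\qquad
\xi(t,x)=2\arsinh\sqrt{\frac{\pi x}{2t}},
\]
and $\alpha(t,x)=x^{-1/2}(\frac t{2\pi x}+\frac14)^{-1/4}$. Differentiation gives
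\begin{equation}\label{eqn:derivs}
\partial_tf=\xi,\qquad \partial_xf=\pi\coth(\xi/2).
\end{equation}
For a real even Schwartz function $\phi$ let
\[
J_\phi(t,Y)=\frac1Y\int_\R|\zeta(\tfrac12+it+iu)|^2\phi(u/Y)\,du .
\]
The next lemma is the usual smoothed form of Atkinson's formula; compare \cite{HB} and \cite[Chapter 7]{Ivic}.

\begin{lemma}\label{lem:atkinson}
Let $t\asymp T$ and $T^{1/9}\le Y\le T^{1/2}$. Uniformly for $\phi$ in a bounded set of real even Schwartz functions,
\[
J_\phi(t,Y)=-\sqrt2\,\im\sum_{n\le T}(-1)^nd(n)\alpha(t,n)\,\widehat\phi\big(Y\xi(t,n)\big)e^{if(t,n)}+O(\log T).
\]
\end{lemma}

\begin{proof}
Write $|\zeta(\frac12+it)|^2=\log\frac t{2\pi}+2\gamma+E'(t)$, where $E$ is the usual error term. Atkinson's formula \cite{Atkinson} states that
\begin{align*}
E(t)={}&\sqrt2\sum_{n\le T}(-1)^nd(n)\frac{\alpha(t,n)}{\xi(t,n)}\cos f(t,n)\\
&-2\sum_{n\le N'(t)}\frac{d(n)}{\sqrt n}\,\frac{\cos(t\log\frac t{2\pi n}-t+\frac\pi4)}{\log\frac t{2\pi n}}+O(\log^2T),
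\end{align*}
where $N'(t)=\frac t{2\pi}+\frac T2-(\frac{T^2}4+\frac{Tt}{2\pi})^{1/2}$. Truncate $J_\phi$ smoothly to $|u|\le YT^\ve$ and integrate by parts. The error term contributes $O(1)$, and so does replacing $N'(t+u)$ by $N'(t)$. The phases in the second sum have derivative $\gg1$, so that sum is negligible. The terms of the first sum with $Y\xi>T^\ve$ are also negligible. In the other terms we freeze the amplitude at $u=0$ and replace $f(t+u,n)$ by $f(t,n)+u\xi(t,n)$. Each term changes by a relative error $\lesssim Y/T$, for a total of $O(1)$.
\end{proof}

Since $\alpha(t,n)\asymp(Tn)^{-1/4}$, the terms with $n\ll T^{1/3}$ contribute $\lesssim1$. From now on $\phi\ge0$ is a fixed even Schwartz function with $\phi\ge1$ on $[-1,1]$ and with $\widehat\phi$ supported in $[-1,1]$. The lemma then gives
\begin{equation}\label{eqn:long}
\int_{|u|\le Y}|\zeta(\tfrac12+it+iu)|^2du\lesssim Y\qquad(T^{1/3}\le Y\le T^{1/2}).
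\end{equation}

\subsection{Prime power moduli}
Let $q=p^b$ be large. We extend $e(\cdot)$ to $\mathbb Q_p$ through the $p$-adic fractional part, and give $\Z_p$ measure one. Let $\A$ be the ring of power series in one variable whose coefficients lie in $\Z_p$ and tend to zero. If $E\ge p$ is a power of $p$, the series in $x+E\A$ form a group under composition, and each is a measure preserving isometry of $\Z_p$. We will use the following form of stationary phase.

\begin{lemma}\label{lem:padic}
Let $g\in\Z_p[[x]]$, let $Q\ge p^2$ be a power of $p$, and put $I=\int_{p\Z_p}e(g(x)/Q)\,dx$. If $p\nmid g'(0)$ then $I=0$. If $p\mid g'(0)$ and $p\nmid g''(0)$, then $g'$ has a unique zero $x_0\in p\Z_p$ and
\[
I=\epsilon\,Q^{-1/2}e(g(x_0)/Q),
\]
where $|\epsilon|=1$ and $\epsilon$ depends only on $Q$ and $g''(0)\bmod p$.
\end{lemma}

\begin{proof}
In the first case $g$ is an isometry onto $g(0)+p\Z_p$. In the second, $g(x)=g(x_0)+\frac12g''(x_0)y^2$ for an isometry $x\mapsto y$ of $p\Z_p$, and $I$ is a Gauss sum.
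\end{proof}

By the approximate functional equation \cite[Theorem 5.3]{IK} and a partition of unity, it suffices to prove Theorem \ref{thm:depth} with $L(\frac12,\chi)$ replaced by
\[
\mathcal D(\chi)=M^{-1/2}\sum_mw(m/M)\chi(m),\qquad 1\ll M\le q^{1/2+\ve},
\]
where $w$ is real, is supported in $[\frac12,2]$ and has bounded derivatives. For primitive $\chi$ there is a unit $A\in\Z_p^\times$ with $\chi(x)=e(A\log x/q)$ on $1+p\Z_p$, where $\log$ is the $p$-adic logarithm. For a power $Y$ of $p$ with $p\le Y<q$, the average of $|\mathcal D(\chi\psi)|^2$ over $\psi\bmod Y$ equals
\[
J(A,Y):=\frac1M\sum_{\substack{m\equiv m'\ (\mathrm{mod}\ Y)\\ p\nmid m}}w\Big(\frac mM\Big)w\Big(\frac{m'}M\Big)e\Big(\frac{A\log(m/m')}q\Big).
\]
This is a non-negative function of $A\bmod q/Y$. For $Y'\ge Y$, its average over the class of $A$ modulo $q/Y'$ is $J(A,Y')$.

Let $Z\ge q^{1/9}$ be a power of $p$. We write $S_Z(A)=J(A,Z)-J(A,pZ)$ for the contribution of the terms in which $Z$ is the exact power of $p$ dividing $m-m'$. Set
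\[
z(v)=\frac Z{e^{Zv}-1},\qquad \K_Z(A,n)=\int_{\Z_p^\times}e\Big(\frac{Av+nz(v)}{q/Z}\Big)dv .
\]
Since $1/z\in v+p\A$, the map $z$ is an isometry of $\Z_p^\times$. Also
\begin{equation}\label{eqn:sZ}
z'(v)=-s_Z(v)^{-2},\qquad s_Z(v):=\frac2Z\sinh\frac{Zv}2\in v+\frac{Z^2}p\A .
\end{equation}
The following is a version of the short second moment formula of \cite{MW}.

\begin{lemma}\label{lem:shortq}
There are coefficients $a_Z(n)\lesssim1$ such that, for $p\nmid A$ and up to a negligible error,
\[
S_Z(A)=\sum_{\substack{|n|\le q^{1+\ve}/Z^2\\ p\nmid n}}a_Z(n)\K_Z(A,n).
\]
In particular $J(A,Y)\lesssim1$ for $Y\ge q^{1/3}$.
\end{lemma}

\begin{proof}
We may assume $Z\le2M$. Write $m=m'+Zl$, where $p\nmid l$ and $|l|\le2M/Z$. Then $\log(m/m')=Zv$ with $z(v)=m'/l$. Poisson summation in $m'$ modulo $Q=q/Z$ gives
\[
S_Z(A)=\sum_l\sum_{j\in\Z}\K_Z(A,jl)\,\frac1M\int_\R w\Big(\frac{x+Zl}M\Big)w\Big(\frac xM\Big)e\Big(-\frac{jx}Q\Big)dx .
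\]
The terms with $|j|>q^\ve Q/2M$ are negligible. By Lemma \ref{lem:padic}, $\K_Z(A,n)$ vanishes if $p\mid n$ and has modulus at most $2Q^{-1/2}$ otherwise. Grouping by $n=jl$ gives the formula. It also shows that $S_Z(A)\lesssim q^{1/2}Z^{-3/2}$. The last claim follows because the diagonal $m=m'$ contributes $O(1)$.
\end{proof}

\section{Upper bounds for the zeta function}\label{sec:upper}

Throughout this section $\kappa>0$ is fixed, and
\[
T^{1/9}\le Z\le T^{1/3},\qquad N=T/Z^2,\qquad F\ge T^\kappa .
\]
We let $\psi$ belong to a bounded set of real even Schwartz functions whose Fourier transforms are supported in $\frac12\le|\eta|\le2$. We let $W\subset[T/2,3T]$ be a $Z$-separated set such that
\begin{equation}\label{eqn:W}
|J_\psi(t,Z)|\ge F/\log^2T\qquad(t\in W).
\end{equation}

\begin{prop}\label{prop:count}
We have $|W|\lesssim T/(ZF)^2$. Moreover, for $1\le C\le\min(F^{1/2},Z)$,
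\[
|W|\lesssim\frac T{Z^2F^2C}\bigg(1+\frac T{F^2Z^{9/2}C^{1/2}}+\frac{T^{2/3}}{F^2Z^3}\bigg).
\]
\end{prop}

The gain of the factor $C$ comes from the next estimate. Put
\[
w(t,x)=(TN)^{1/4}\alpha(t,x)\,\widehat\psi\big(Z\xi(t,x)\big).
\]
For $t\asymp T$ this weight is supported on $x\asymp N$, and its derivatives with respect to $t/T$ and $x/N$ are bounded. For $m\in\Z$ define
\[
K_m(t,t')=\int_0^\infty w(t,x)w(t',x)\,e^{if(t,x)-if(t',x)}e(-mx)\,dx,
\]
and for $y\ge1$ set
\[
\eta(y)=Z^{-3/2}y^{-1/2}+T^{-1/3}.
\]

\begin{prop}\label{prop:norm}
There is a constant $c_0>0$ such that for $W_0\subset W$ and $1\le|m|\le c_0Z$,
\[
\|K_m\|_{W_0}^2\lesssim\frac{N^2}F\big(1+|W_0|\,\eta(|m|)\big).
\]
\end{prop}

We postpone the proofs of the two propositions and derive the theorems.

\begin{proof}[Proof of Theorem \ref{thm:large}]
Let $R$ be the number of intervals, and take $\kappa=\ve/3$. By \eqref{eqn:long} we may assume $G\lesssim T^{1/3}$. Choose
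\begin{equation}\label{eqn:choice}
Y=\max\big(H,\ T^{-\kappa}\min(G,T^{4/9}/G)\big),\qquad F=G/Y\ge T^\kappa .
\end{equation}
Let $t$ be the centre of one of the intervals. Let $Y_1$ be the largest number $2^jY\le T^{1/2}$, with $j\ge0$, such that
\[
\int_{|u|\le Y_1}|\zeta(\tfrac12+it+iu)|^2du\ge FY_1 .
\]
The inequality holds for $j=0$, and \eqref{eqn:long} shows that $Y_1\le T^{1/3}$. We have $J_\phi(t,Y_1)\ge F$. Split $\widehat\phi(Y_1\eta)$ by a smooth dyadic partition of unity into even pieces supported on $\frac12\le Z|\eta|\le2$, where $Z=Y_1,2Y_1,\ldots$ and $Z\le T^{1/3}$. What remains is supported on $|\eta|\ll T^{-1/3}$ and contributes $\lesssim1$ by Lemma \ref{lem:atkinson}. Hence $t$ satisfies \eqref{eqn:W} for some $Z$, with $\psi$ depending only on $Y_1/Z$.

There are $O(\log^2T)$ pairs $(Y_1,Z)$. Fix one, and let $W$ be a maximal $Z$-separated set of the corresponding centres. By the maximality of $Y_1$, the mass within distance $2Z$ of a point of $W$ is less than $2FZ$. Each point of $W$ therefore accounts for at most $2FZ/G=2Z/Y$ intervals. So for some pair we have $R\lesssim|W|Z/Y$.

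If $G\le T^{2/9}$, the first bound of Proposition \ref{prop:count} gives $R\lesssim T/G^2\le T^{11/9}G^{-3}$. This suffices because $H\ge T^{1/9}$.

If $G>T^{2/9}$, take $C=\min(F^{1/2},Z)$. Since $F\lesssim T^{2/9}\le Z^2$, we have $C\gtrsim F^{1/2}$. By \eqref{eqn:choice},
\[
Z^2F\ge YG\ge T^{4/9-\kappa},\qquad Z^3F^2\ge YG^2\ge T^{2/3-\kappa}.
\]
The bracket in Proposition \ref{prop:count} is thus $\lesssim T^{9\kappa/4}$, and
\[
R\lesssim\frac{T^{1+9\kappa/4}}{G^2F^{1/2}}=\frac{T^{1+9\kappa/4}(GY)^{1/2}}{G^3}.
\]
Finally $GY\le\max(GH,T^{4/9})\lesssim T^{1/3}H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zeta}]
First let $H\ge T^{1/9}$, and put
\[
X(t)=\int_{|h|\le H}|\zeta(\tfrac12+it+ih)|^2dh-2H\Big(\log\frac t{2\pi}+2\gamma\Big)=E(t+H)-E(t-H)+O(1).
\]
The mean square estimate for increments of $E$, due to Jutila and refined by Ivi\'c \cite{Ivic09}, gives $\int_T^{2T}X(t)^2dt\lesssim TH$ in this range. So the $t$ with $|X(t)|\le3HT^\ve$ contribute $\lesssim T^{1+\ve}H^2$ to $\int_T^{2T}|X|^3$.

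Partition the line into intervals $I$ of length $H$, with masses $\mu_I=\int_I|\zeta(\frac12+iu)|^2du$. If $|X(t)|>3HT^\ve$, then $[t-H,t+H]$ meets some $I$ with $\mu_I\ge|X(t)|/3$. Summing Theorem \ref{thm:large} over dyadic $G$, we find that these $t$ contribute
\[
\ll H\sum_{\mu_I\ge HT^\ve}\mu_I^3\lesssim T^{7/6+\ve}H^{3/2},
\]
where $I$ runs over intervals in $[T/2,3T]$. Since $H\le T^{1/3}$, it follows that $\frac1T\int_T^{2T}|X|^3\lesssim T^{1/6}H^{3/2}$. Expanding the cube and applying Cauchy--Schwarz to the term linear in $X$ gives the asymptotic formula, and with it the upper bound.

Now let $H<T^{1/9}$, and use intervals $I$ of length $T^{1/9}$. Theorem \ref{thm:large} gives $\sum_I\mu_I^3\lesssim T^{11/9}$. Let $\mu_I^*$ be the total mass of $I$ and its two neighbours. For $t\in I$ the inner integral in $\MoM_{T,H}(3,1)$ is at most $\mu^*_I$, and its integral over $I$ is at most $2H\mu_I^*$. Hence
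\[
T\,\MoM_{T,H}(3,1)\le2H\sum_I(\mu_I^*)^3\lesssim HT^{11/9}.\qedhere
\]
\end{proof}

\subsection*{Proof of Proposition \ref{prop:count}}

By Lemma \ref{lem:atkinson} and \eqref{eqn:W}, each $t\in W$ satisfies
\[
\bigg|\sum_n(-1)^nd(n)w(t,n)e^{if(t,n)}\bigg|^2\gtrsim F^2(TN)^{1/2}=F^2NZ .
\]
By Poisson summation, the Gram matrix of the vectors $(w(t,n)e^{if(t,n)})_n$ is $\sum_mK_m$. Since $\sum_{n\asymp N}d(n)^2\lesssim N$, we obtain for every $W_0\subset W$
\begin{equation}\label{eqn:halasz}
|W_0|F^2Z\lesssim\sum_{m\in\Z}\|K_m\|_{W_0}.
\end{equation}
By \eqref{eqn:derivs},
\begin{equation}\label{eqn:shape}
f(t,x)-f(t',x)=\int_{t'}^t\xi(u,x)\,du=\frac{t-t'}Z\,g\Big(\frac xN\Big).
\end{equation}
Here $g'\asymp-g''\asymp1$, and the derivatives of $g$ with respect to $x/N$, $t/T$ and $t'/T$ are bounded. Integration by parts gives $K_0(t,t')\ll N(1+|t-t'|/Z)^{-2}$, so $\|K_0\|_{W_0}\ll N$. It also shows that the terms with $m\ne0$ are negligible in total, apart from those with $t-t'\asymp mT/Z$.

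Let $W_0$ be the part of $W$ in an interval of length $c_1CT/Z$, where $c_1>0$ is a small constant. Then only $|m|\le\min(c_0,\frac12)C$ matter in \eqref{eqn:halasz}. Put $L=N/(F^2Z)=T/(F^2Z^3)$. If $C=1$ then only $m=0$ occurs, and $|W_0|\lesssim L$. In general, Proposition \ref{prop:norm} and the bound $\sum_{m\le C}\eta(m)^{1/2}\ll C\eta(C)^{1/2}$ give
\begin{equation}\label{eqn:key}
|W_0|\lesssim L+LCF^{-1/2}\Big(1+\big(|W_0|\,\eta(C)\big)^{1/2}\Big).
\end{equation}
As $C\le F^{1/2}$, this implies $|W_0|\lesssim L(1+L\eta(C))$. We need $O(Z/C)$ intervals to cover $W$, and both bounds follow. \qed

\subsection*{Proof of Proposition \ref{prop:norm}}

Put $\Lambda=|m|T/Z=|m|NZ$. We first describe the kernel.

\begin{lemma}\label{lem:kernel}
Let $t_1,t_2\in W$. For $i=1,2$ and $u\in[T/4,4T]$ we have, up to a negligible error,
\[
K_m(u,t_i)=(N/|m|)^{1/2}a_i(u)e^{i\varphi_i(u)},
\]
where $a_i$ is supported on $|u-t_i|\asymp\Lambda$ and $a_i^{(j)}\ll_j\Lambda^{-j}$. On the common support of $a_1$ and $a_2$,
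\begin{equation}\label{eqn:difference}
\varphi_1'(u)-\varphi_2'(u)=\frac{\sqrt{t_2}-\sqrt{t_1}}{m\sqrt u}\,\big(1+r(u)\big)\ll\frac1Z,\qquad r^{(j)}\ll_jZ^{-2}\Lambda^{-j}\quad(j\ge0).
\end{equation}
The same statements hold for $Z\partial_uK_m$.
\end{lemma}

\begin{proof}
In view of \eqref{eqn:shape}, the first claim is the method of stationary phase with parameters \cite{KPY}. The large parameter is $|m|N\ge T^{1/3}$. The kernel $Z\partial_uK_m$ has the same phase, and an amplitude of the same kind because $Z\xi\asymp1$.

Let $x$ be the stationary point, and write $\xi=\xi(u,x)$ and $\xi'=\xi(t_i,x)$. By \eqref{eqn:derivs} we have $\varphi_i'(u)=\xi\asymp1/Z$ and $\coth(\xi/2)-\coth(\xi'/2)=2m$. Also $u\sinh^2(\xi/2)=t_i\sinh^2(\xi'/2)$. Eliminating $\xi'$ gives
\[
\frac{t_i}u=1-2m\sinh\xi+4m^2\sinh^2(\xi/2)=(1-m\xi)^2+m\xi^3g_1(\xi,m\xi).
\]
Here and below each $g_j$ is a fixed function analytic near the origin. Put $\sigma_i=(1-\sqrt{t_i/u})/m$. If $c_0$ is small then so is $m\xi$, and taking square roots gives $\sigma_i=\xi+\xi^3g_2(\xi,m\xi)$. Inverting this relation,
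\[
\varphi_i'(u)=\sigma_i+\rho(\sigma_i),\qquad \rho(\sigma)=\sigma^3g_3(\sigma,m\sigma).
\]
For $\sigma\ll1/Z$ we have $\rho^{(j)}(\sigma)\ll_jZ^{j-3}$, and also $\sigma_i^{(j)}(u)\ll_jZ^{-1}\Lambda^{-j}$. Finally $\sigma_1-\sigma_2=(\sqrt{t_2}-\sqrt{t_1})/(m\sqrt u)$. So \eqref{eqn:difference} holds with $r=\int_0^1\rho'(\sigma_2+s(\sigma_1-\sigma_2))\,ds$.
\end{proof}

The next lemma expresses the fact that a product of two kernels interacts with few terms of Lemma \ref{lem:atkinson}.

\begin{lemma}\label{lem:resonance}
Suppose that $b_n^{(j)}(u)\ll_j(Tn)^{-1/4}T^{-j}$ for $j\ge0$. Then for either choice of sign,
\[
\sum_{T^{1/3}<n\ll N}\bigg|\int b_n(u)a_1(u)\overline{a_2(u)}\,e^{i(\varphi_1(u)-\varphi_2(u)\pm f(u,n))}du\bigg|\lesssim\Lambda\,\eta(|m|).
\]
\end{lemma}

\begin{proof}
Call the phase $\Theta_n$. The $j$th derivative of $\xi(u,n)-\sqrt{2\pi n/u}$ is $O_j(Z^{-3}T^{-j})$. Together with \eqref{eqn:difference}, this shows that for a constant $\beta_n$
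\[
\Theta_n'(u)=\beta_nu^{-1/2}+r_n(u),\qquad r_n^{(j)}\ll_jZ^{-3}\Lambda^{-j}.
\]
Split the integral smoothly into $O(\Lambda/\lambda)$ pieces of length $\lambda=\min(\Lambda,(\Lambda Z^3)^{1/2})$, in a way that does not depend on $n$. On a piece containing $u_0$ we have
\[
\Theta_n'(u)=\Theta_n'(u_0)(u_0/u)^{1/2}+\tilde r_n(u),\qquad \tilde r_n(u)=r_n(u)-r_n(u_0)(u_0/u)^{1/2}.
\]
Our choice of $\lambda$ gives $\tilde r_n^{(j)}\ll_j\lambda^{-j-1}$ for $j\ge0$. We may therefore absorb $\exp(i\int_{u_0}^u\tilde r_n)$ into the amplitude. Integration by parts now shows that the piece is negligible unless $|\Theta_n'(u_0)|\le T^\ve/\lambda$.

This condition confines $\xi(u_0,n)$ to a fixed interval of length $2T^\ve/\lambda$. Since $\partial_x\xi\asymp(Tx)^{-1/2}$, it holds for $\lesssim1+(TN_1)^{1/2}/\lambda$ integers $n\in[N_1,2N_1]$. Each of them contributes $O(\lambda(TN_1)^{-1/4})$. Summing over dyadic $T^{1/3}\le N_1\ll N$ and over the pieces gives
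\[
\lesssim\Lambda\big(T^{-1/3}+(T/Z)^{1/2}\lambda^{-1}\big).
\]
If $\lambda=\Lambda$ then the second term in the bracket is at most $(Z/T)^{1/2}\le T^{-1/3}$. Otherwise it equals $Z^{-3/2}|m|^{-1/2}$.
\end{proof}

Now take a unit vector $(c_t)_{t\in W_0}$ and put $h(u)=\sum_{t\in W_0}K_m(u,t)c_t$. Our weight is
\[
\mathcal M(u)=J_\phi(u,2ZT^\ve)\ge0 .
\]
By \eqref{eqn:W} and the decay of $\psi$, the mass of $|\zeta|^2$ within distance $ZT^\ve$ of any $t\in W$ is $\gg FZ/\log^2T$. Hence $\mathcal M(u)\gg FT^{-2\ve}$ for $|u-t|\le Z$. Sobolev's inequality on the disjoint intervals $|u-t|<Z/2$ gives
\begin{equation}\label{eqn:majorant}
F\sum_{t\in W_0}|h(t)|^2\ll\frac{T^{2\ve}}Z\int_{T/4}^{4T}\mathcal M(u)\big(|h(u)|^2+|Zh'(u)|^2\big)du .
\end{equation}
Lemma \ref{lem:kernel} applies equally to $h$ and $Zh'$, so we only treat $h$.

Expand $\mathcal M$ by Lemma \ref{lem:atkinson}; only $n\ll N$ occur. The error term and the terms with $n\le T^{1/3}$ are together $\lesssim1$. By \eqref{eqn:difference} we have $\Lambda|\varphi_1'-\varphi_2'|\asymp|t_1-t_2|/Z$, so integration by parts gives
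\[
\int a_1\overline{a_2}\,e^{i(\varphi_1-\varphi_2)}du\ll\Lambda\big(1+|t_1-t_2|/Z\big)^{-2}.
\]
As $W_0$ is $Z$-separated, this part of $\mathcal M$ contributes $\lesssim N\Lambda/(|m|Z)=N^2$ to $Z^{-1}\int\mathcal M|h|^2$. For the other terms we open the square and apply Lemma \ref{lem:resonance} with $d(n)\lesssim1$. They contribute
\[
\lesssim N^2\eta(|m|)\sum_{t_1,t_2\in W_0}|c_{t_1}c_{t_2}|\le N^2\eta(|m|)\,|W_0| .
\]
Inserting both bounds into \eqref{eqn:majorant} proves the proposition. \qed

\section{Upper bounds for prime power moduli}\label{sec:depth}

In this section $Z$ is a power of $p$ with $q^{1/9}\le Z\le q^{1/3}$, and
\[
Q=q/Z,\qquad N=q/Z^2,\qquad F\gg q^\kappa,\qquad \eta(y)=Z^{-3/2}y^{-1/2}+q^{-1/3}.
\]
Recall that $q=p^b$. We let $W$ be a set of units modulo $Q$ such that
\begin{equation}\label{eqn:Wq}
S_Z(A)\ge\frac F{2b},\qquad J(A,Z)\ge\frac F2\qquad(A\in W).
\end{equation}

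\begin{prop}\label{prop:countq}
Both bounds of Proposition \ref{prop:count} hold for $W$, with $q$ in place of $T$.
\end{prop}

For an integer $k$ divisible by $p$, define an isometry $\gamma_k$ of $\Z_p^\times$ by $z(\gamma_k(v))=z(v)+k$. The kernels that replace $K_m$ are
\[
B_k(A,A')=\int_{\Z_p^\times}e\Big(\frac{Av-A'\gamma_k(v)}Q\Big)dv .
\]
By Parseval's identity, $B_k$ is a contraction of $\ell^2(\Z/Q\Z)$.

\begin{prop}\label{prop:normq}
Let $0<|k|<Z$, and let $P\ge p$ be the exact power of $p$ dividing $k$. For a unit $A'$ we have $B_k(A,A')=0$ unless $P$ is the exact power of $p$ dividing $A-A'$. Moreover, for $W_0\subset W$,
\[
\|B_k\|_{W_0}^2\lesssim\frac1F\big(1+|W_0|\,\eta(Z/P)\big).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:depth}]
Let $H_0$ be the least power of $p$ with $H_0\ge q^{1/9}$. It suffices to show that
\begin{equation}\label{eqn:cubes}
\sum_{A\in(\Z/(q/H_0)\Z)^\times}\big(H_0J(A,H_0)\big)^3\lesssim q^{11/9}.
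\end{equation}
Indeed, the theorem then follows for $H\le H_0$ from $\sum x_i^3\le(\sum x_i)^3$, and for $H\ge H_0$ from H\"older's inequality.

The terms of \eqref{eqn:cubes} with $J(A,H_0)\le q^{3\kappa}$ contribute $\ll q^{11/9+9\kappa}$. Let $R$ be the number of $A$ with $H_0J(A,H_0)\ge G$, where $G\ge H_0q^{3\kappa}$. By Lemma \ref{lem:shortq} we may assume $G\lesssim q^{1/3}$. Choose $Y$ as in \eqref{eqn:choice}, with $q,H_0$ in place of $T,H$, and round it up to a power of $p$. Put $F=G/Y$.

Each $A$ counted by $R$ has $J(A,Y)\ge F$. Let $Z=p^jY<q$ be maximal with $J(A,Z)\ge F(1-j/2b)$. Lemma \ref{lem:shortq} shows that $Z\le q^{1/3}$. By maximality \eqref{eqn:Wq} holds, and $J(A,Z)\le pJ(A,pZ)\le pF$. So the class of $A$ modulo $q/Z$ contains at most $pFZ/G=pZ/Y$ of the classes counted by $R$. Hence $R\lesssim|W|Z/Y$ for some $Z$ and some set $W$ satisfying \eqref{eqn:Wq}.

With Proposition \ref{prop:countq} in place of Proposition \ref{prop:count}, the calculation in the proof of Theorem \ref{thm:large} gives $R\ll q^{11/9+3\kappa}G^{-3}$. Summing over dyadic $G$ and taking $\kappa$ small proves \eqref{eqn:cubes}.
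\end{proof}

\subsection*{Proof of Proposition \ref{prop:countq}}

We may assume that $C$ is a power of $p$. Let $W_0$ be the part of $W$ in one class modulo $Z/C$, and put $V(n)=\sum_{A\in W_0}\K_Z(A,n)$. By \eqref{eqn:Wq}, Lemma \ref{lem:shortq} and Cauchy--Schwarz,
\[
F^2|W_0|^2\lesssim N\sum_{|n|\le Nq^\ve}|V(n)|^2 .
\]
Let $K=\lfloor Zq^{-\ve}/10p\rfloor$. For these $n$ we have $|K^{-1}\sum_{0\le j<K}e(npj/Q)|\gg1$. We insert the square of this average and extend the sum to all $n\bmod Q$. Parseval's identity in the variable $z(v)$ gives
\[
\sum_{n\bmod Q}|V(n)|^2e(nk/Q)=\sum_{A,A'\in W_0}B_k(A,A').
\]
With $L=N/(F^2Z)$, we conclude that
\[
|W_0|\lesssim L\sum_{|k|<Z,\ p\mid k}\|B_k\|_{W_0}.
\]
The term $k=0$ is at most $1$. By the first part of Proposition \ref{prop:normq}, only multiples of $Z/C$ contribute. In particular $|W_0|\lesssim L$ if $C=1$. For each power $y\le C$ of $p$ there are at most $2y$ values of $k$ with $Z/P=y$. So the second part of Proposition \ref{prop:normq} gives \eqref{eqn:key}, and hence $|W_0|\lesssim L(1+L\eta(C))$. It remains to sum over the $Z/C$ classes. \qed

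\subsection*{Proof of Proposition \ref{prop:normq}}

We lift all residue classes to $\Z_p$, and put $E=Z^2/p$ and $D=Q/P$. With $\tau=1/z\in v+p\A$ we have $\tau(\gamma_k(v))=\tau(v)/(1+k\tau(v))$. Therefore
\[
\gamma_k(v)=v-kg(v),\qquad g\in v^2+p\A,
\]
and the numerator of the phase of $B_k(A,A')$ is $(A-A')v+kA'g(v)$. Apply Lemma \ref{lem:padic} on each class modulo $p$, after removing the common power of $p$. The integral vanishes unless $(A-A')/P$ is a unit, which is the first claim. In the remaining case
\begin{equation}\label{eqn:Bformula}
B_k(A,A')=\epsilon\,D^{-1/2}e(\varphi(A)/Q).
\end{equation}
Here $\epsilon$ does not depend on $A$, the function $\varphi$ is analytic, and $\varphi'(A)$ is the stationary point $v$. This point solves $A=A'\gamma_k'(v)$. Since $-z'=(z+Z/2)^2-Z^2/4$, the equation becomes
\[
\frac{A'}A=\frac{z'(\gamma_k(v))}{z'(v)}=1+2k\frac{\sinh Zv}Z+k^2s_Z(v)^2\in(1+kv)^2+kE\A .
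\]
Take the square root congruent to $1$ modulo $p$. We find that $\sigma:=(\sqrt{A'/A}-1)/k$ is given by a series in $v+E\A$. Inverting it,
\begin{equation}\label{eqn:vsigma}
\varphi'(A)=\sigma+E\rho(\sigma)\qquad\text{for some }\rho\in\A .
\end{equation}
We can now prove the analogue of Lemma \ref{lem:resonance}.

\begin{lemma}\label{lem:resonanceq}
Let $A_1,A_2$ be units, and let $Z_1$ be a power of $p$ with $Z\le Z_1\le q^{1/3}$. Then
\[
\sum_{A\bmod Q}S_{Z_1}(A)B_k(A,A_1)\overline{B_k(A,A_2)}\lesssim\eta(Z/P).
\]
\end{lemma}

\begin{proof}
We may assume that $A_1\equiv A_2\pmod P$ and that $A=A_1+Pt$ with $t\in\Z_p$. Put $\omega(t)=\sqrt{A_1/A}\in1+P\A$. The quantities $\sigma_1,\sigma_2$ attached to $A_1,A_2$ lie in $\A$ as functions of $t$, and
\[
\sigma_1-\sigma_2=\frac{1-\sqrt{A_2/A_1}}k\,\omega(t).
\]
Expand $S_{Z_1}$ by Lemma \ref{lem:shortq}. By Lemma \ref{lem:padic} and \eqref{eqn:sZ}, the integral $\K_{Z_1}(A,n)$ is a sum of one term $\epsilon(Z_1/q)^{1/2}e(\varphi_3(A)/Q)$ for each $\nu\in\Z_p^\times$ with $\nu^2=n/A_1$. Here $\epsilon$ is independent of $t$, and
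\[
\varphi_3'(A)=(Z_1/Z)\,v,\qquad s_{Z_1}(v)=\nu\,\omega(t).
\]
In particular $v\in\nu\omega+E\A$. Combining this with \eqref{eqn:Bformula} and \eqref{eqn:vsigma}, the sum in the lemma is
\begin{equation}\label{eqn:triple}
\lesssim\Big(\frac{Z_1}q\Big)^{1/2}\sum_{n,\nu}\bigg|\int_\Omega e(\Theta(t)/D)\,dt\bigg|,\qquad \Theta'\in\beta\omega+E\A,
\end{equation}
up to a negligible error. The set $\Omega\subset\Z_p$ is a union of classes modulo $p$, and $\beta\in\Z_p$ is a constant depending on $\nu$.

Let $U\ge p$ be the least power of $p$ with $D\mid EU^2$, so that $U\ll1+D^{1/2}/Z$. Split $\Omega$ into classes $t=t_0+Ux$, where $x\in\Z_p$. The function $\Theta'(t)-\Theta'(t_0)\omega(t)/\omega(t_0)$ lies in $E\A$ and vanishes at $t_0$. We integrate its Taylor series term by term, noting that $U^{j-1}/(j+1)\in\Z_p$ for $j\ge1$ because $p$ is odd. This gives
\[
\Theta(t_0+Ux)=\Theta(t_0)+U\Theta'(t_0)\big(x+pg_1(x)\big)+EU^2g_2(x),\qquad g_1,g_2\in\A .
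\]
The last term does not affect $e(\Theta/D)$, and $x\mapsto x+pg_1(x)$ preserves measure. So the class contributes nothing unless $D\mid U\Theta'(t_0)$.

For fixed $t_0$, this condition determines $(Z_1/Z)v$ modulo $D/U$. Since $n=A\,s_{Z_1}(v)^2$, it determines $n$ modulo $DZ/(UZ_1)$ whenever that number is at least $1$. In every case the number of contributing pairs $(n,\nu)$ is
\[
\lesssim1+\frac q{Z_1^2}\cdot\frac{UZ_1}{DZ}=1+\frac{UZ}{yZ_1}\ll1+\frac{q^{1/2}}{y^{1/2}ZZ_1},
\]
where $y=Z/P$, so that $D=qy/Z^2$. There are at most $U$ classes, each of measure $1/U$. Hence \eqref{eqn:triple} is
\[
\lesssim(Z_1/q)^{1/2}+y^{-1/2}Z^{-1}Z_1^{-1/2}\le\eta(y).\qedhere
\]
\end{proof}

To finish, take a unit vector $(c_{A'})_{A'\in W_0}$ and put $h(A)=\sum_{A'\in W_0}B_k(A,A')c_{A'}$. Then $h$ is supported on units and $\sum_A|h(A)|^2\le1$. Since $J\ge0$, the second condition in \eqref{eqn:Wq} gives
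\[
\frac F2\sum_{A\in W_0}|h(A)|^2\le\sum_{A\bmod Q}J(A,Z)|h(A)|^2 .
\]
By Lemma \ref{lem:shortq}, on units $J(A,Z)$ differs from $\sum_{Z\le Z_1\le q^{1/3}}S_{Z_1}(A)$ by $\lesssim1$. Opening the square and applying Lemma \ref{lem:resonanceq}, we see that the right-hand side is $\lesssim1+|W_0|\,\eta(Z/P)$. This proves Proposition \ref{prop:normq} and completes the proof of Theorem \ref{thm:depth}. \qed

\begin{thebibliography}{99}

\bibitem{Atkinson}
F. V. Atkinson, \textit{The mean-value of the Riemann zeta function}, Acta Math. 81 (1949): 353--376.

\bibitem{BK}
E. C. Bailey, J. P. Keating, \textit{On the moments of the moments of $\zeta(1/2+it)$}, arXiv:2006.04503 (2020).

\bibitem{Bourgain}
J. Bourgain, \textit{On $\Lambda(p)$-subsets of squares}, Israel J. Math. 67 (1989): 291--311.

\bibitem{Curran}
M. J. Curran, \textit{Freezing transition and moments of moments of the Riemann zeta function}, arXiv:2301.10634 (2023).

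\bibitem{Curran2}
M. J. Curran, \textit{Correlations of the Riemann zeta function}, Mathematika 70 (2024).

\bibitem{dFP}
A. de Faveri, M. Pandey, \textit{The sixth moment of the Riemann zeta function}, arXiv:2610.01035 (2026).

\bibitem{FK}
Y. V. Fyodorov, J. P. Keating, \textit{Freezing transitions and extreme values: random matrix theory, $\zeta(1/2+it)$ and disordered landscapes}, Philos. Trans. Roy. Soc. A 372 (2014): 20120503.

\bibitem{Green}
B. Green, \textit{Roth's theorem in the primes}, Ann. of Math. 161 (2005): 1609--1636.

\bibitem{GM}
L. Guth, J. Maynard, \textit{New large value estimates for Dirichlet polynomials}, arXiv:2405.20552 (2024).

\bibitem{HB}
D. R. Heath-Brown, \textit{The twelfth power moment of the Riemann zeta-function}, Q. J. Math. 29 (1978): 443--462.

\bibitem{Ivic}
A. Ivi\'c, \textit{The Riemann Zeta-Function}, John Wiley \& Sons, New York (1985).

\bibitem{Ivic05}
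A. Ivi\'c, \textit{On moments of $|\zeta(1/2+it)|$ in short intervals}, in The Riemann Zeta Function and Related Themes, Ramanujan Math. Soc. Lect. Notes Ser. 2: 81--97.

\bibitem{Ivic09}
A. Ivi\'c, \textit{On the divisor function and the Riemann zeta-function in short intervals}, Ramanujan J. 19 (2009): 207--224.

\bibitem{IK}
H. Iwaniec, E. Kowalski, \textit{Analytic Number Theory}, American Mathematical Society, Providence, RI (2004).

\bibitem{KPY}
E. M. K{\i}ral, I. Petrow, M. P. Young, \textit{Oscillatory integrals with uniformity in parameters}, J. Th\'eor. Nombres Bordeaux 31 (2019): 145--159.

\bibitem{MW}
D. Mili\'cevi\'c, D. White, \textit{Twelfth moment of Dirichlet $L$-functions to prime power moduli}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 22 (2021): 1879--1898.

\end{thebibliography}
\end{document}
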